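\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,tikz}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\check R}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Razumov--Stroganov correspondence for Aztec triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The domino tilings of Di Francesco's Aztec triangle are counted by a product that resembles the alternating sign matrix formula. We show that the resemblance extends to the Razumov--Stroganov correspondence, which reappears one rank higher. Deleting the dominoes of a tiling from the square grid leaves an $\mathfrak{sl}_3$ web. We prove that for a uniformly random tiling this web, once reduced, follows the stationary distribution of a nearest neighbor Markov chain on webs. This gives a combinatorial meaning to every component of the ground state of the open $A_2$ model, whose sum rule Di Francesco found in 2005. The proof evaluates a solution of the $\mathfrak{sl}_4$ boundary qKZ equations in two ways.
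\end{abstract}

\maketitle

\section{Introduction}

The Aztec triangle $\T_n$ is the union of the unit squares centered at the lattice points $(x,y)$ with
\[
x\ge1,\qquad 0\le y-x\le 2n-1,\qquad x+y\le 4n,
\]
other than $(2,2),(4,4),\dots,(2n,2n)$. We use the same symbol for its planar dual graph (the thick edges in Figure \ref{fa}), so that domino tilings are perfect matchings. These regions go back to \cite{DFG}. Di Francesco \cite{DF21} conjectured that their numbers of tilings are
\begin{equation}\label{eaa}
\M(\T_n)=2^{n(n-1)/2}\prod_{i=0}^{n-1}\frac{(4i+2)!}{(n+2i+1)!}=1,\ 4,\ 60,\ 3328,\ \dots
\end{equation}
This was proved with computer assistance in \cite{KKS,CHK}, and combinatorially by Byun and Ciucu \cite{BC}; see \cite{LN,Yos} for related later work. Much of the interest in \eqref{eaa} comes from its likeness to the formula for alternating sign matrices. The known proofs leave open how far this likeness goes.

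Alternating sign matrices carry more structure than their number shows. Each of them determines a noncrossing matching. For a uniformly random matrix, this matching follows the stationary distribution of the Markov chain driven by the Temperley--Lieb generators. This is the correspondence conjectured by Razumov and Stroganov \cite{RS} and proved by Cantini and Sportiello \cite{CS}.

The Markov chain belongs to $\mathfrak{sl}_2$, and it has analogues for all $\mathfrak{sl}_k$. Di Francesco and Zinn-Justin \cite{DFZJ}, and Di Francesco \cite{DF05} for open boundaries, showed that suitable sums of the components of their ground states are given by product formulas. These generalize the numbers of alternating sign matrices and of vertically symmetric ones. As far as we know, no counting problem has been found that accounts for the individual components when $k>2$.

The purpose of this paper is to show that for $k=3$ and open boundaries, the required objects are the domino tilings of Aztec triangles. The role of noncrossing matchings is played by Kuperberg's webs \cite{Kup}.

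A {\it web} is a trivalent bipartite graph embedded in a disk, with edges directed from black to white. Edges may end on the boundary, in which case they are called {\it legs}. Directed arcs and circles without vertices are allowed. To {\it reduce} a web, repeat the following operations for as long as possible:

\medskip
$(i)$ erase a circle;

$(ii)$ replace an inner face with two sides, together with the two edges attached to it, by a single edge;

$(iii)$ delete the vertices and sides of an inner face with four sides, and join the four loose edges in one of the two noncrossing ways, chosen by a fair coin.

\medskip
\noindent The result is called {\it non-elliptic}. Its distribution does not depend on the order of the operations (see Theorem \ref{tba}).

If legs $i$ and $i+1$ have the same direction, the move $\sH_i$ joins them at a new vertex, and connects this vertex to a second new vertex carrying two new legs. If legs $0$ and $1$ have opposite directions, the move $\sC$ joins them to each other and inserts a new arc in their place.

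Set $N=n+\lfloor n/2\rfloor$. The states of the {\it web chain of order $n$} are the non-elliptic webs with consecutive inward legs $1,\dots,N$, preceded by one outward leg $0$ when $n$ is odd. Each of the moves $\sH_1,\dots,\sH_{N-1}$ is performed at rate $1$. When $n$ is odd, $\sC$ is also performed at rate $1/2$. The web is reduced after each move. For even $n$, the generator is, up to normalization, the Hamiltonian of the open $A_2$ model of \cite{DF05}, written in Kuperberg's basis.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.55]
\foreach \x/\a/\b in {1/1/7,2/2/8,3/3/9,4/4/9,5/5/8,6/6/7} \draw (\x,\a)--(\x,\b);
\foreach \y/\a/\b in {2/1/2,3/1/3,4/1/4,5/1/5,6/1/6,7/1/6,8/2/5,9/3/4} \draw (\a,\y)--(\b,\y);
\foreach \x/\a/\b in {1/1/6,2/3/7,3/3/8,4/5/8,5/5/7} \draw[line width=1.8pt] (\x,\a)--(\x,\b);
\foreach \y/\a/\b in {3/1/3,4/1/3,5/1/5,6/1/5,7/2/5,8/3/4} \draw[line width=1.8pt] (\a,\y)--(\b,\y);
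\foreach \j in {1,3,5} {\draw (1,\j) to[bend left=70] (1,\j+1);
  \draw[dotted,thick] (\j,\j) to[bend right=40] (\j+1,\j+1);}
\foreach \j in {1,2,3} {\draw (\j,6+\j)--++(-0.6,0.6); \draw (3+\j,10-\j)--++(0.6,0.6);}
\end{tikzpicture}
\caption{The graph $\T_n$ (thick edges) inside $\widehat\T_n$, for $n=3$. Vertices joined by a dotted curve are identified.}
\label{fa}
\end{figure}

To turn tilings into webs, we complete $\T_n$ to the graph $\widehat\T_n$ of Figure \ref{fa}. Take the subgraph of the square grid induced by the points with
\[
x\ge1,\qquad 0\le y-x\le2n,\qquad x+y\le4n+1,
\]
and color $(x,y)$ black if $x+y$ is even. Then for $j=1,\dots,n$:

\medskip
$(a)$ add a second edge between $(1,2j-1)$ and $(1,2j)$, to the left of the first;

$(b)$ identify $(2j-1,2j-1)$ with $(2j,2j)$;

$(c)$ attach a {\it northwestern} leg to $(j,2n+j)$ and a {\it northeastern} leg to $(n+j,3n+1-j)$.

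\medskip
The vertices of $\T_n$ now have degree four, and all the others have degree three. Deleting the edges of a perfect matching $T$ of $\T_n$ therefore leaves a web.

We finish by attaching a fixed piece of honeycomb to the northwestern legs, numbered $1,\dots,n$ from the left. For $s=n,n-2,\dots$, as long as $s\ge2$, apply $\sH_1,\dots,\sH_{s-2}$ in this order, and then join legs $s-1$ and $s$ at a new vertex carrying a single new leg. Call the result $W(T)$. Its legs, read clockwise from the left, are those of a state of the web chain of order $n$.

\begin{theo}\label{taa}
For every $n\ge1$, the web chain of order $n$ has a unique stationary distribution. It is the distribution of the web obtained by reducing $W(T)$, where $T$ is a uniformly random domino tiling of the Aztec triangle $\T_n$.
\end{theo}

For example, for $n=4$ there are five states. Three of them consist of two tripods, with legs $123|456$, $234|156$ and $345|126$. The other two are trees in which the legs are paired as $12|34|56$ and $23|45|16$. Solving the balance equations gives the probabilities
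\[
\tfrac{10}{26},\quad\tfrac{3}{26},\quad\tfrac{3}{26},\quad\tfrac{8}{26},\quad\tfrac{2}{26}.
\]
By the theorem, the $3328$ tilings of $\T_4$ contribute total weights $1280$, $384$, $384$, $1024$ and $256$ to these webs. For $n=3$ the $60$ tilings contribute $28$, $8$ and $24$ to the three states.

In general, the product \eqref{eaa} is a common denominator of all the stationary probabilities, up to a power of $2$. The stationary distribution can be sampled exactly in polynomial time, because perfect matchings of planar graphs can. In the other direction, for even $n$ the law of the reduced web is invariant under reversing the order of the legs, although $\T_n$ has no such symmetry.

The proof regards the square grid as an $\mathfrak{sl}_4$ web, and a perfect matching as the set of edges carrying one of the four colors, as in the state sum of \cite{MOY}. One rank lower, this is the familiar passage from lozenge tilings to fully packed loops on the honeycomb \cite{Res}; for earlier links between plane partitions and the rank one qKZ equations see \cite{DF07}. Statistical models of webs, including at our value of $q$, were studied in \cite{LGJ}. The new point is that a single solution of the $\mathfrak{sl}_4$ boundary qKZ equations, taken at the root of unity belonging to $\mathfrak{sl}_3$, contains both the sum over tilings and the ground state. The argument does not use \eqref{eaa}. It is not bijective, and we do not treat $k>3$.

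\section{The proof}

We deduce Theorem \ref{taa} from two results, one about webs and one about the qKZ equations. Throughout,
\[
q^z=e^{\pi iz/4},\qquad [z]=\frac{q^z-q^{-z}}{q-q^{-1}},
\]
so that $[1]=[3]=1$, $[2]=\sqrt2$, $[4]=0$ and $[2-z]=[2+z]$.

Let $V$ be the complex vector space with basis the letters $0,1,2,3$, and let $U$ be the span of $1,2,3$. Tensor powers have bases consisting of words. For a set $S$ of letters put $\omega_S=\sum_w q^{\inv w}w$, where $w$ runs over the orderings of $S$ and $\inv$ counts inversions.

Let $e$ be the operator on $V^{\otimes2}$ whose $(w',w)$ entry is $q^{\inv w+\inv w'-1}$ if $w$ and $w'$ are orderings of the same two distinct letters, and $0$ otherwise. Write $e_i$ for $e$ acting in positions $i,i+1$. These operators satisfy the Hecke relations: $e_i^2=[2]e_i$, distant ones commute, and
\[
A_i:=e_ie_{i+1}e_i-e_i=e_{i+1}e_ie_{i+1}-e_{i+1}.
\]
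The operator $A_i$ acts in positions $i,i+1,i+2$. Its $(w',w)$ entry is $q^{\inv w+\inv w'-3}$ if $w$ and $w'$ are orderings of the same three distinct letters, and $0$ otherwise. We write $E_i$ for the idempotent $e_i/\sqrt2$. In $V^{\otimes r}$, the intersection of the images of $E_1,\dots,E_{r-1}$ is spanned by the $\omega_S$ with $|S|=r$.

Consider linear combinations of webs with a fixed boundary, modulo the relations expressed by $(i)$--$(iii)$, a square being the average of its two resolutions. Note that these relations preserve the sum of the coefficients.

\begin{theo}[Kuperberg \cite{Kup}, Khovanov and Kuperberg \cite{KK}]\label{tba}
The non-elliptic webs form a basis of this space.\footnote{ The usual relations have the factors $[3]$ and $[2]$ in $(i)$ and $(ii)$, and a sum in $(iii)$; take $v=q$ in \cite{KK}. Ours are obtained by giving each vertex the weight $2^{-1/4}$. The injectivity statement follows from the unitriangular expansion of the non-elliptic webs proved in \cite{KK}, which holds over $\mathbb Z[v,v^{-1}]$.} A web in a horizontal strip with $r$ legs at the bottom and $s$ at the top, all directed upwards, determines a linear map $U^{\otimes r}\to U^{\otimes s}$, compatibly with the relations, with stacking and with juxtaposition. The move $\sH_i$ gives $E_i$, a white tripod below a black one gives $A_i/\sqrt2$, and a black tripod gives a nonzero multiple of $\omega_{\{1,2,3\}}$. For $r=0$ the resulting map from the space of webs to $U^{\otimes s}$ is injective.
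\end{theo}

For the second result, define
\[
\R_i(u)=\frac{[1-u]+[u]e_i}{[1+u]}.
\]
These operators satisfy the Yang--Baxter equation, and $\R_i(u)\R_i(-u)=1$. They act as the identity on the image of $E_i$, and
\[
\R_i(0)=1,\qquad \R_i(1)=E_i,\qquad \R_i(2)=2E_i-1.
\]
Let $K_i(\kappa)$ multiply by $\kappa$ the words whose $i$th letter is $0$, and fix the other words. Put $g(z)=1-q^{-2z}$, and for $a=1,2,3$ let
\begin{align*}
F_0(z_1,\dots,z_n)&=\prod_{i}g(z_i)\prod_{i<j}[z_j-z_i+1][z_i+z_j-1],\\
F_a(z_1,\dots,z_n)&=\prod_{i<j}[z_j-z_i+1][z_i+z_j+a-1].
\end{align*}

\begin{theo}\label{tbb}
There are vectors $\Phi(z_1,\dots,z_{4n})\in V^{\otimes4n}$ and $\Psi(z_1,\dots,z_{3n})\in U^{\otimes3n}$, whose coefficients are Laurent polynomials in the $q^{2z_i}$, with the following properties.

$(a)$ Both satisfy the exchange relation
\begin{equation}\label{eba}
\Phi(\dots,z_{i+1},z_i,\dots)=\R_i(z_{i+1}-z_i)\,\Phi(\dots,z_i,z_{i+1},\dots).
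\end{equation}

$(b)$ With $\kappa_L(z)=g(2-z)/g(z)$ and $\kappa_R(z)=g(4-z)/g(3+z)$, we have
\begin{align*}
\Phi(2-z,\dots)&=K_1(\kappa_L(z))\,\Phi(z,\dots),\\
\Phi(\dots,1-z)&=K_{4n}(\kappa_R(z))\,\Phi(\dots,z).
\end{align*}

$(c)$ The vector $\Psi$ is unchanged by $z_1\mapsto1-z_1$, and also by $z_{3n}\mapsto1-z_{3n}$.

$(d)$ The coefficient of $0^n1^n2^n3^n$ in $\Phi$ is $F_0F_1F_2F_3$, each factor taken at its own block of $n$ arguments. For each word $w$ in the letters $1,2,3$, the coefficient of $0^nw$ in $\Phi$ is $F_0(z_1,\dots,z_n)\Psi_w(z_{n+1},\dots,z_{4n})$.
\end{theo}

Solutions such as $\Psi$ were introduced in \cite{DF05}. The vector $\Phi$ is one rank higher and has a boundary parameter, like the rank one solution of \cite{HL}. The proof of Theorem \ref{tbb} is given in Section 3.

We refer to the use of $(a)$ as {\it exchanging} two arguments, and to the use of $(b)$ or $(c)$ as {\it reflecting} one. Call two consecutive arguments of the form $(z+1,z)$ a {\it pair}. Since $\R_i(1)=E_i$, a pair in positions $i,i+1$ forces $\Phi$ or $\Psi$ to lie in the image of $E_i$. The pairs $(z+1,z)$ and $(z+u+1,z+u)$ are exchanged by
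\begin{equation}\label{ebb}
\rho(u)=\R_2(u-1)\R_1(u)\R_3(u)\R_2(u+1),
\end{equation}
where the indices refer to the four positions involved.

\begin{lem}\label{tbc}
If $|S|=r$ and $a\in S$, then
\[
\R_r(u-r+1)\cdots\R_2(u-1)\R_1(u)\,(a\otimes\omega_S)=\frac{[r-u]}{[1+u]}\;\omega_S\otimes a.
\]
\end{lem}

{\it Proof.} The Yang--Baxter equation gives $\R_{i+1}(v-1)\R_i(v)E_{i+1}=E_i\R_{i+1}(v)\R_i(v-1)$. Hence the left hand side lies in the images of $E_1,\dots,E_{r-1}$. As the letters are only permuted, it is a multiple of $\omega_S\otimes a$. Consider the coefficient of a word ending in $aa$. Each of the first $r-1$ operators $\R_i(v)$ must move $a$ one step to the right, which contributes $[v]/[1+v]$. The last one acts on $aa$, and contributes $[1-v]/[1+v]$. The product telescopes. $\hfill\square$

\medskip
{\it Proof of Theorem \ref{taa}.} We start with uniqueness. By one application of $(iii)$, the product $\sH_i\sH_{i+1}\sH_i$ is the average of $\sH_i$ and the move that closes three legs by a tripod and inserts a new tripod in their place. From any state, the chain can therefore reach the web made of consecutive tripods (preceded by an arc, created by $\sC$, when $n$ is odd). So there is only one closed class.

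The generator of the chain is
\[
\mathcal L=\sum_{i=1}^{N-1}(\sH_i-1)+\tfrac12(\sC-1),
\]
the last term being present only for odd $n$. It remains to show that $\mathcal L$ annihilates $\sum_TW(T)$. For $n=1$ there is a single state, so assume $n\ge2$.

Let $\eps=(\eps_1,\dots,\eps_n)$ be small and generic, and set $\delta_{2j-1}=\eps_j$ and $\delta_{2j}=-\eps_j$. In Steps 1--3 we move the arguments of $\Phi$ from a point where its value is obvious to a point where it yields $\Psi$. In Step 4 we show that as $\eps\to0$, the operators used on the way build the sum over tilings. In Step 5 we read off the stationarity.

\medskip
{\it Step 1. The southeastern side.} Take as arguments of $\Phi$ the quadruples
\[
(2+\eps_j,\ 1+\eps_j,\ \eps_j,\ -1+\eps_j),\qquad j=1,\dots,n.
\]
Neighbors within a quadruple form a pair. Thus $\Phi$ is a multiple of $\omega^{\otimes n}$, where $\omega=\omega_{\{0,1,2,3\}}$. The multiple is not zero. Indeed, by exchanging only arguments from different quadruples, we can bring the first members of all quadruples to the front, then the second members, and so on. At that point the product in Theorem \ref{tbb}$(d)$ does not vanish.

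Now do the following for $j=1,\dots,n$ in turn. Move the last two arguments of the $j$th quadruple to the right end. Reflect, exchange and reflect, which turns them into the pair $(2-\eps_j,1-\eps_j)$. Then move them back. By Lemma \ref{tbc}, passing the later quadruples in either direction only produces nonzero scalars. We obtain
\begin{equation}\label{ebc}
\Phi(2+\delta_1,1+\delta_1,\dots,2+\delta_{2n},1+\delta_{2n})=\lambda\,\omega'(\eps_1)\otimes\cdots\otimes\omega'(\eps_n),\qquad\lambda\ne0,
\end{equation}
where
\[
\omega'(t)=K_4(\kappa_R(t))\,\R_3(2-2t)\,K_4(\kappa_R(t-1))\,\omega .
\]

The vector $\omega'(t)$ is holomorphic at $t=0$, and by \eqref{ebc} it lies in the image of $E_3$. Since $\kappa_R(0)=0$, no word of $\omega'(0)$ ends in $0$. Being in the image of $E_3$, it then has no word with $0$ in the third position either. On the remaining part of $\omega$ the three operators act trivially. Therefore {\it $\omega'(0)$ is the part of $\omega$ in which $0$ is one of the first two letters}.

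\medskip
{\it Step 2. Sweeping out the triangle.} For $b=1,\dots,n$ in turn, take the leftmost pair, which is $(2+\delta_b,1+\delta_b)$. Reflect, exchange and reflect at the left end, which turns it into $(1-\delta_b,-\delta_b)$. Then move it to the right past the pairs $(2+\delta_c,1+\delta_c)$, for $c=b+1,\dots,2n$.

All the operators involved are holomorphic at $\eps=0$. There $\kappa_L(2)=0$ and $\kappa_L(1)=1$, so the reflection of the pair becomes $E_1Q$, where $Q=K_1(0)$ deletes the words that begin with $0$. Each passage becomes $\rho(1)$, and
\[
\rho(1)E_1=E_3E_1(2E_2-1)E_1=E_3A_1/\sqrt2,\qquad A_1E_1=A_1.
\]
So at $\eps=0$ the $b$th sweep is a nonzero multiple of
\begin{equation}\label{ebd}
O_b=E_{L-1}A_{L-3}\cdots A_3A_1Q,\qquad L=2(2n-b+1).
\end{equation}

\medskip
{\it Step 3. From $\Phi$ to $\Psi$.} Move the arguments $2+\delta_{n+2},\dots,2+\delta_{2n}$, in this order, to the positions $2,\dots,n$. Then extract the words that begin with $0^n$, and drop this prefix. Since $F_0(2,\dots,2)\ne0$, Theorem \ref{tbb}$(d)$ shows that we are left with a nonzero multiple of
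\[
\Psi(1+\delta_{n+1},\dots,1+\delta_{2n},\;1-\delta_n,-\delta_n,\;\dots,\;1-\delta_1,-\delta_1).
\]

Let $h=\lceil n/2\rceil+1$. Permute the first $n$ arguments into the order
\[
1+\eps_h,\dots,1+\eps_n,\quad(1+\eta),\quad1-\eps_n,\dots,1-\eps_h.
\]
The middle term, in which $\eta=-\eps_{h-1}$, is present only for odd $n$. At $\eps=0$ the operators used for this are the identity.

For $s=n,n-2,\dots$, as long as $s\ge2$, reflect the first argument $1+\eps_j$ to $-\eps_j$ and move it to position $s$. There it forms a pair with $1-\eps_j$. At $\eps=0$ this is the operator $E_{s-1}\cdots E_1$. We arrive at
\begin{equation}\label{ebe}
\Psi\bigl((1+\eta),\ 1+y_1,y_1,\ \dots,\ 1+y_N,y_N\bigr).
\end{equation}
Here $y_1=-\eps_n$, while each of $\eta,y_2,\dots,y_N$ is of the form $\pm\eps_j$ with $j<n$.

Let $Z(\eps)\in U^{\otimes3n}$ be the result of applying the operations of Steps 2 and 3 to $\omega'(\eps_1)\otimes\cdots\otimes\omega'(\eps_n)$. It is holomorphic at $\eps=0$. Because $\lambda\ne0$ in \eqref{ebc}, {\it for generic $\eps$ the vector $Z(\eps)$ is a scalar multiple of} \eqref{ebe}.

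\medskip
{\it Step 4. The sum over tilings.} Given a web with the legs of a state, end each of the legs $1,\dots,N$ in a fork, that is, in a new black vertex with two legs. By Theorem \ref{tba} the result determines a vector in $U^{\otimes3n}$, which we denote by $\iota(W)$. Joining the two legs of a fork undoes it, by $(ii)$, so $\iota$ is injective. We claim that
\begin{equation}\label{ebf}
Z(0)=c\sum_T\iota(W(T)),\qquad c\ne0.
\end{equation}

Put $v=O_n\cdots O_1\,\omega'(0)^{\otimes n}$, and draw it as a diagram of upward strands. A factor $\omega'(0)$ is a black vertex emitting four strands. A factor $A_i$ or $E_i$ is a white vertex that receives the strands, joined by an edge to a black vertex above it that emits them.

This diagram is $\widehat\T_n$, with a fork on each northeastern leg and an extra strand to the left of each northwestern leg. The correspondence is as follows.
\begin{itemize}
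\item The $j$th factor $\omega'(0)$ is the vertex formed in $(b)$. Its strands leave $(2j-1,2j-1)$ to the west and north, and $(2j,2j)$ to the west and north.
\item The factor $A_{2x-1}$ of $O_b$ is the edge joining $(x,x+2b-1)$ to $(x,x+2b)$. It receives its strands from the west, south and east, and emits them to the west, north and east.
\item The strand that leaves $(1,2b-1)$ to the west enters $(1,2b)$ from the west. It is the edge added in $(a)$, and $Q$ acts on it.
\item The factor $E_{L-1}$ of $O_b$ is the vertex $(2n+1-b,2n+b)$ with its fork.
\end{itemize}

At $\eps=0$, the exchanges at the beginning of Step 3 are $\binom n2$ operators $E_i$. A word of $v$ that survives the extraction of $0^n$ has its $n$ zeros in the first $2n-1$ positions, as the later positions are not touched. No two of these zeros are adjacent, since the letters in positions $2j-1,2j$ come out of the same factor of $O_n$, while the first operator to act on position $2j$ or $2j+1$ is $E_{2j}$. So the zeros are in positions $1,3,\dots,2n-1$, and each of the operators must move a zero to the left, with weight $1/\sqrt2$. Up to a constant, the effect is to require the letter $0$ on the $n$ extra strands and to drop them.

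Now expand $v$ according to which strands carry the letter $0$. Mark these strands, and mark also the vertical edge of each factor $A_i$ none of whose strands carries $0$. The vertices with a northeastern leg meet no marked edge. Every other vertex of $\widehat\T_n$ meets exactly one, which for a vertex with a northwestern leg is its extra strand. The edges added in $(a)$ are not marked, because of $Q$. The edges leaving the points $(2j,2j)$ are not marked, by Step 1. Hence the remaining marked edges form a perfect matching $T$ of $\T_n$, and every perfect matching arises once.

Fix $T$, and consider what the factors do to the letters $1,2,3$.
\begin{itemize}
\item A factor $A_i$ whose vertical edge is marked acts as $\sqrt2$ times a white tripod below a black one.
\item If instead $0$ enters it in place $p$ and leaves it in place $p'$, where $p,p'\in\{1,2,3\}$, it acts on the other two strands as $q^{p-2}q^{p'-2}\sqrt2\,E$.
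\item A factor $\omega'(0)$ with $0$ in place $p'\in\{1,2\}$ gives $q\cdot q^{p'-2}\omega_{\{1,2,3\}}$.
\end{itemize}
In each case we get the corresponding piece of $\widehat\T_n$ with the marked edges deleted. An edge of $T$ that leaves its black end in place $p'$ enters its white end in place $4-p'$, so its two powers of $q$ cancel. The remaining scalars do not depend on $T$. Finally, the operators $E_{s-1}\cdots E_1$ of Step 3 attach the honeycomb in the definition of $W(T)$, with its forks. This proves \eqref{ebf}.

\medskip
{\it Step 5. Stationarity.} The vector \eqref{ebe} lies in the subspace $P$ fixed by the idempotents $E_i$ belonging to its $N$ pairs, and hence so does $Z(\eps)$. The moves $\sH_i$ and $\sC$ act on $P$: join the two strands of each pair, perform the move, and put back the forks. This action is compatible with $\iota$.

The exchange of the $i$th and $(i+1)$st pairs acts on the vector as $E_1E_3\,\rho(u)\,E_1E_3$, in the notation of \eqref{ebb}. This is a combination of webs that begin by joining each of the two pairs and end with two forks. Its coefficients sum to $1$, since this is so for each $\R_i(u)$. Between the joins and the forks only two non-elliptic webs fit, the identity and $\sH_i$. So the exchange acts as
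\[
\alpha(u)+(1-\alpha(u))\,\sH_i .
\]
Here $\sH_i$ is a multiple of $e_3A_1e_3$, so it annihilates $\omega_{\{1,2\}}\otimes\omega_{\{1,2\}}$. Applying Lemma \ref{tbc} twice to this vector gives
\[
\alpha(u)=\frac{[1-u]}{[2+u]}\cdot\frac{[2-u]}{[1+u]}=1-\frac\pi2u+O(u^2).
\]

A pair $(1+y,y)$ at either end is turned into $(1-y,-y)$ by reflecting, exchanging and reflecting. This leaves the vector unchanged, by Theorem \ref{tbb}$(c)$ and because $\R_i(u)$ fixes the image of $E_i$.

When $n$ is odd, reflecting the first pair $(1+y,y)$ requires taking it past the argument $1+\eta$ and back. By the same reasoning, this acts as $\beta(y)+(1-\beta(y))\sC$. Here $\sC$ is a multiple of $A_1$, so it annihilates $1\otimes\omega_{\{1,2\}}$, and Lemma \ref{tbc} gives
\[
\beta(y)=\frac{[2-y+\eta]}{[1+y-\eta]}\cdot\frac{[1-y-\eta]}{[2+y+\eta]}=1-\frac\pi2y+O(|\eps|^2).
\]

Now take the first pair of \eqref{ebe} to the right end, reflect it, bring it back, and reflect it at the left end. All the arguments return to their original values. Thus the product $S(\eps)$ of the operators used fixes \eqref{ebe}, and therefore
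\begin{equation}\label{ebg}
S(\eps)Z(\eps)=Z(\eps).
\end{equation}
The move $\sH_i$ occurs in $S(\eps)$ twice, with $u=y_{i+1}-y_1$ and with $u=-y_1-y_{i+1}$. For odd $n$ the move $\sC$ occurs once, with $y=-y_1$. It follows that $S(\eps)$ is holomorphic at $\eps=0$ as an operator on $P$, and that
\[
S(\eps)=1-\pi y_1\mathcal L+O(|\eps|^2).
\]
Since $y_1=-\eps_n$, the terms of first order in \eqref{ebg} give $\mathcal LZ(0)=0$. By \eqref{ebf} and the injectivity of $\iota$, we conclude that $\mathcal L\sum_TW(T)=0$. $\hfill\square$

\section{Proof of Theorem \ref{tbb}}

We build $\Phi$ from one of its coefficients by means of the Demazure--Lusztig operators, as in \cite{DFZJ,KT}. For a function $f$, let $f^{s_i}$ be obtained by interchanging $z_i$ and $z_{i+1}$, and set
\[
D_if=\frac{[1+u]f^{s_i}-q^{-u}f}{[u]},\qquad u=z_{i+1}-z_i .
\]
The $D_i$ satisfy the braid relations and $(D_i-q)(D_i+q^{-1})=0$. Moreover
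\begin{equation}\label{eca}
(D_i+q^{-1})f=\frac{[1+u]f^{s_i}-[1-u]f}{[u]},
\end{equation}
which vanishes exactly when $f/[1+u]$ is symmetric in $z_i$ and $z_{i+1}$. In the variables $x_i=q^{2z_i}$ we have
\[
D_if=qf^{s_i}+(q-q^{-1})\,x_i\,\frac{f^{s_i}-f}{x_{i+1}-x_i}.
\]
So $D_i$ preserves the space of Laurent polynomials in which all the exponents lie between $-n$ and $n-1$. The product $F_0F_1F_2F_3$ belongs to this space.

The reflection properties will follow from the next lemma, which describes how one letter crosses a whole block.

\begin{lem}\label{tca}
Let
\[
G(z_1,\dots,z_n)=\prod_i\gamma(z_i)\prod_{i<j}[z_j-z_i+1][z_i+z_j],
\]
and let $\xi$ be a constant. Suppose that $(1-\xi q^{2t})f(t)/\gamma(t)$ is a polynomial in $[t]^2$ of degree at most $n$. Then, with $z=z_{n+1}$,
\[
D_n\cdots D_1\bigl(f(z_1)G(z_2,\dots,z_{n+1})\bigr)=\gamma(z)\,(1-\xi q^{-2z-2})\,I(z),
\]
where $I$, which also depends on $z_1,\dots,z_n$, satisfies $I(z)=I(-1-z)$.
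\end{lem}

{\it Proof.} We use throughout the identity $[a-b][a+b]=[a]^2-[b]^2$. Put $\varphi=f/\gamma$. We first show that for arbitrary $f$ the left hand side equals
\begin{equation}\label{ecb}
G(z_1,\dots,z_{n+1})\sum_{j=1}^{n+1}\frac{q^{z_j-z}\,\varphi(z_j)}{[z-z_j+1]\prod_{l\ne j}([z_j]^2-[z_l]^2)},
\end{equation}
where $G$ in $n+1$ variables is defined by the same product.

Expanding the operators gives $\sum_jc_jf(z_j)$, with coefficients $c_j$ that do not depend on $f$. A single term contributes to each of the last two:
\begin{align*}
c_{n+1}&=G(z_1,\dots,z_n)\prod_{l\le n}\frac{[z-z_l+1]}{[z-z_l]},\\
c_n&=\frac{q^{z_n-z}}{[z_n-z]}\,G(z_1,\dots,z_{n-1},z)\prod_{l<n}\frac{[z_n-z_l+1]}{[z_n-z_l]}.
\end{align*}
Both agree with \eqref{ecb}. For $i<n$ we have $D_iD_n\cdots D_1=D_n\cdots D_1D_{i+1}$, so the left hand side is annihilated by $D_i+q^{-1}$. Its quotient by $G(z_1,\dots,z_n)$ is therefore symmetric in $z_1,\dots,z_n$. The same holds for \eqref{ecb}, so the other coefficients agree as well.

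Let $\bar z=-1-z$. We have
\[
\frac{q^{t-z}}{[z-t+1]}=\frac{q^{-2z-1}-q^{2t+1}}{(q-q^{-1})([t]^2-[\bar z]^2)},
\]
and the numerator on the right vanishes at $t=\bar z$. For a function $\theta$ write
\[
\partial\theta=\sum_t\frac{\theta(t)}{\prod_{t'\ne t}([t]^2-[t']^2)},
\]
where $t$ and $t'$ run over the $n+2$ points $z_1,\dots,z_n,z,\bar z$. The sum in \eqref{ecb} is then
\[
\frac{q^{-2z-1}\,\partial\varphi-q\,\partial(q^{2t}\varphi)}{q-q^{-1}}.
\]

The divided difference $\partial$ annihilates polynomials in $[t]^2$ of degree at most $n$. By hypothesis, then, $\partial\varphi=\xi\,\partial(q^{2t}\varphi)$. So the sum is a constant multiple of $(1-\xi q^{-2z-2})\,\partial(q^{2t}\varphi)$, and $\partial(q^{2t}\varphi)$ is invariant under $z\mapsto\bar z$. Finally, $G(z_1,\dots,z_{n+1})/\gamma(z)$ depends on $z$ only through the factors
\[
[z-z_l+1][z+z_l]=[z+\tfrac12]^2-[z_l-\tfrac12]^2,
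\]
which are invariant too. $\hfill\square$

\medskip
{\it Proof of Theorem \ref{tbb}.} Give the sorted word $0^n1^n2^n3^n$ the coefficient $F_0F_1F_2F_3$. For its rearrangements, define
\[
\Phi_{\dots ba\dots}=D_i\,\Phi_{\dots ab\dots}\qquad(a<b\text{ in positions }i,i+1),
\]
which is consistent by the braid relations. All other words get the coefficient $0$. Define $\Psi$ in the same way from $F_1F_2F_3$. Then $(d)$ holds by construction.

By \eqref{eca}, the exchange relation says that $e_i\Phi$ is obtained by applying $D_i+q^{-1}$ to each coefficient of $\Phi$. For words with distinct letters in positions $i,i+1$, this follows from the definition and the quadratic relation. For a word with equal letters there, the braid relations move $D_i+q^{-1}$ past the operators that define its coefficient. It becomes an operator $D_j+q^{-1}$ acting within one block of the sorted word, and this annihilates $F_0F_1F_2F_3$. The same applies to $\Psi$, so $(a)$ is proved.

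It remains to prove $(b)$ and $(c)$. The operators $D_i$ that do not involve the last position commute with the reflection of the last argument. So at the right end it is enough to check, for each letter $a$, the word obtained from the sorted one by moving a single $a$ to that end. The same goes for the left end.

Let $X_a(z)=[z+(a-1)/2]^2$, which is invariant under $z\mapsto1-a-z$. Let $\mathcal P_a$ be the space of polynomials in $X_a$ of degree at most $n-1$. Since
\[
[z_j-z_i+1][z_i+z_j+a-1]=X_{a+1}(z_j)-X_{a-1}(z_i),
\]
the product $F_a$ lies in $\mathcal P_{a+1}$ as a function of its last argument, and in $\mathcal P_{a-1}$ as a function of its first. For $a=0$ this holds after dividing by $g$ of that argument.

Move one letter $a$ to the right, a block at a time. We claim that once it stands just after the block of $b$'s, where $a\le b\le3$, the coefficient as a function of its argument $z$ lies in
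\begin{equation}\label{ecc}
\mathcal P_{b+1}\quad\text{if }a>0,\qquad\qquad g(z+b)\,\mathcal P_{b+1}\quad\text{if }a=0.
\end{equation}

We have just seen this for $b=a$. To pass from $b-1$ to $b$, shift the variables by putting $t=z+(b-1)/2$. This does not change the $D_i$, and it turns $F_b$ into the function $G$ of Lemma \ref{tca} with $\gamma=1$. If $a>0$, apply the lemma with $\xi=0$. If $a=0$, write $g(z+b-1)=1-\xi q^{-2t}$. The lemma applies because $(1-\xi q^{2t})(1-\xi q^{-2t})$ is linear in $[t]^2$.

We find that the new coefficient is $1$, respectively $g(z+b)$, times a function $I$ that is invariant under $z\mapsto-b-z$. As a rational function of $q^{2z}\in\mathbb C^*$, the function $I$ can only have a simple pole, at the zero of $g(z+b)$. Invariance rules this out, since it would force a second pole or a pole of even order. So $I$ is an invariant Laurent polynomial with exponents at most $n-1$, which means that $I\in\mathcal P_{b+1}$. This proves \eqref{ecc}.

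For $b=3$ the reflection is $z\mapsto-3-z$. All the functions have period $4$, so we may replace it by $z\mapsto1-z$. This gives the statements about the right end in $(b)$ and $(c)$.

At the left end, the letter $0$ needs no moving: $F_0/g(z_1)$ lies in $\mathcal P_{-1}$, so it is invariant under $z_1\mapsto2-z_1$. To move a letter $a>0$ to the left across the block of $b$'s, reverse the order of the variables and put $t=(1-b)/2-z$. This takes the operators $D_i$ to operators of the same form, and $F_b$ to $\pm G$.

For $b>0$, Lemma \ref{tca} with $\gamma=1$ and $\xi=0$ shows as before that $\mathcal P_b$ is carried into $\mathcal P_{b-1}$. After the block of $1$'s we are in $\mathcal P_0$, which proves the rest of $(c)$. For $b=0$ we have $\gamma(t)=1-q^{-1}q^{2t}$, and the lemma applies with $\xi=q^{-1}$. Its prefactor $(1-\xi q^{2t})(1-\xi q^{-2t-2})$ is itself invariant under $t\mapsto-1-t$. So the coefficient is invariant under $z\mapsto2-z$, and this completes the proof of $(b)$. $\hfill\square$

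\end{document}
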